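\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Feyn}{\mathrm{Feyn}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Kappa classes, wheels and the high degree cohomology of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the even $\kappa$-classes act nontrivially on the wheel classes in $H_c^{2g}(\M_g)$ for large odd $g$, and that gluing to a large wheel class is injective on the whole cohomology of $\M_h$. It follows that $H^{4g-10}(\M_g)$ and $H^{4g-13}(\M_g)$ are nonzero for infinitely many $g$, which leaves degree $4g-7$ as the only open case of the vanishing conjecture of Kontsevich and Church--Farb--Putman.
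\end{abstract}
\maketitle

\section{Introduction}
The rational cohomology of the moduli space of curves $\M_g$ vanishes in degrees $\geq 4g-5$ \cite{Harer,CFP12,MSS}. Kontsevich \cite{Kontsevich} and Church, Farb and Putman \cite{CFP14} conjectured that for each fixed $k\geq 0$
\begin{equation}\tag{$V_k$}
H^{4g-6-k}(\M_g)\cong H_c^{2g+k}(\M_g)^*=0\qquad\text{for all sufficiently large $g$.}
\end{equation}
Chan, Galatius and Payne \cite{CGP} disproved $(V_0)$. In particular, for odd $g\geq 3$ there is a class $\sigma_g\in W_0H_c^{2g}(\M_g)$ that pairs nontrivially with the wheel graph with $g$ spokes. We fix any such class.

Payne and Willwacher \cite{PW2} then disproved $(V_k)$ for $k=2,3,5,6,8,9,10,12,13$ by a computation in weight $2$. Computations in higher weights extended the list to all $k\leq 73$ except $k=1,4,7,71$, see \cite{PW11} and \cite[Corollary 7.4]{CLPW}. The gaps at $k=1,4,7$ have remained through all of these works. For $k=4$ and $k=7$ we know only of isolated nonzero groups in the literature, such as $H_c^{10}(\M_3)$ and $H_c^{27}(\M_{10})$.

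In this paper we settle $(V_4)$ and $(V_7)$. Instead of computing one weight at a time, we show that two geometric operations do not kill known classes. Let $\pi:\M_{g,1}\to\M_g$ be the universal curve.

\begin{thm}\label{thm:main1}
Let $i\geq 1$ and let $g\geq 20i+3$ be odd. Then $\psi^i\,\pi^*\sigma_g\neq 0$ in $H_c^{2g+2i}(\M_{g,1})$. If $i$ is even, then
\[
\kappa_i\,\sigma_g\neq 0\quad\text{in } H_c^{2g+2i}(\M_g).
\]
\end{thm}

For the second operation let $N>h\geq 2$ with $N$ odd. The boundary stratum $\M_{h,1}\times\M_{N,1}$ of $\MM_{h+N}$ gives a connecting homomorphism $\tau$ in compactly supported cohomology, and we set
\[
\mu_N:H_c^{m}(\M_h)\to H_c^{m+2N+3}(\M_{h+N}),\qquad
\mu_N(\alpha)=\tau(\psi\,\pi^*\alpha\times\pi^*\sigma_N).
\]
This map raises $k$ by $3$ and the weight by $2$.

\begin{thm}\label{thm:main2}
The map induced by $\mu_N$ on $\gr_wH_c^\bullet(\M_h)$ is injective if $N\geq 10w+23$. In particular, $\mu_N$ is injective on all of $H_c^\bullet(\M_h)$ if $N\geq 60h$.
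\end{thm}

\begin{cor}\label{cor:main}
We have $H^{4g-10}(\M_g)\neq 0$ for all odd $g\geq 43$, and $H^{4g-13}(\M_g)\neq 0$ for all even $g\geq 106$. The statement $(V_k)$ is false for every $k\neq 1$.
\end{cor}

We do not decide $(V_1)$, which is related to the vanishing of the first cohomology of Kontsevich's graph complex \cite[Section 1]{PW11}. We also make no claim on the growth of the groups for $k=4,7$.

The closest predecessor of Theorem \ref{thm:main2} is \cite[Theorem 1.2]{PW2}, which finds the exterior square of the weight $0$ cohomology inside the weight $2$ cohomology. It corresponds to the case $w=0$. At the other extreme one may take $\alpha$ of top degree. Theorem \ref{thm:main2} then gives a homology class of degree $4N-3$ of the genus $N$ mapping class group with one boundary component that survives $h$ stabilizations, for $2\leq h\leq N/60$.

The method comes from Willwacher's paper \cite{Willwacher} on the dg dual of the BV operad. There, the homotopy quotient by a circle action is modeled by a variable $v$ on a leg, two Feynman transforms are compared by reading strings of bivalent $\Delta$-vertices as decorations of edges and legs, and the main identity is a recursion for $\psi$-classes in genus zero. The application in \cite{Willwacher} is to handlebody groups. We apply the same devices to a version $\sP$ of the BV operad in all genera, whose Feynman transform computes the cohomology of $\M_g$. The gain is that the homology of $\sP$ is polynomial in the number of legs, which fails for $H_\bullet(\MM_{g,n})$. We combine this with a Chern--Weil construction, which moves a large wheel into the range where polynomial functors vanish.

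Section \ref{sec:notation} collects prerequisites, and section \ref{sec:P} introduces $\sP$. Section \ref{sec:wheel} contains the Chern--Weil construction, which is used in section \ref{sec:attach} to attach wheels to cycles. The two theorems are proven in sections \ref{sec:proof1} and \ref{sec:proof2}.

\section{Notation and prerequisites}\label{sec:notation}

\subsection{Conventions}
All coefficients are rational. Complexes are homologically graded, obey the Koszul sign rule, and carry a second grading by weight that the differential preserves. We write $[p]=\{0,\dots,p\}$ and $[-1]=\emptyset$. A \emph{loop} is an edge with equal endpoints, and a \emph{bridge} is an edge whose removal disconnects a graph.

\subsection{Modular operads and the Feynman transform}
The spaces $\sM((g,S))=H_\bullet(\MM_{g,S})$ form a modular operad \cite{GK}, in which the weight is the degree. We add an identity $\id\in\sM((0,2))$ and a unit $1\in\sM((0,1))$. Composing with the unit is the pushforward that forgets a marking. Compositions with values of type $(0,0)$ or $(1,0)$ will not occur. We write $c_n\in \sM((0,n))$ for the class of a point, so that $c_1=1$ and $c_2=\id$.

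The Feynman transform $\Feyn(\sM)((g,n))$ is spanned by connected stable graphs of genus $g$ with $n$ legs, with vertices decorated by $\sM$, modulo isomorphism. Edges have degree $1$ and weight $0$. The differential is the sum of the contractions of all edges, including loops.

\subsection{The Getzler--Kapranov complex}\label{sec:GK}
Deligne's weight spectral sequence \cite{Deligne} identifies
\[
H_m(\gr_w\Feyn(\sM)((g,n)))\cong \big(\gr_wH_c^m(\M_{g,n})\big)^*,
\]
see \cite{GK} and \cite[Section 2]{PW2}. By functoriality of this spectral sequence, the following chain maps are dual to the indicated operations on the weight graded cohomology. Here all genera are at least $2$.
\begin{itemize}
\item The cap product with $\psi$ at a leg, and the sum over all vertices of the cap products with $\kappa_i$, are dual to multiplication by $\psi$ and $\kappa_i$. We use the convention $\kappa_i=\pi_*\psi^{i+1}$, for which $\pi^*\kappa_i=\kappa_i-\psi^i$.
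\item The map $\pi_*:\Feyn(\sM)((g,1))\to\Feyn(\sM)((g,0))$ forgets the leg, and gives zero if its vertex becomes unstable. It is dual to $\pi^*$.
\item The map $\rho:\Feyn(\sM)((h+N,0))\to\Feyn(\sM)((h,1))\otimes\Feyn(\sM)((N,1))$ of degree $-1$ cuts a bridge in all possible ways. It is dual to $\tau$.
\end{itemize}
Let $\pi^!:\Feyn(\sM)((h,0))\to\Feyn(\sM)((h,1))$ be the sum over all vertices of the Gysin pullbacks to the universal curve. It is a chain map of degree $2$ and weight $2$. Since $\kappa_0=2g-2+n$ on $\MM_{g,n}$, we have
\begin{equation}\label{equ:kappa0}
\pi_*(\psi\cap\pi^!z)=(2h-2)z.
\end{equation}

\subsection{Wheels}\label{sec:sigma}
Kontsevich's graph complex is the quotient of $\gr_0\Feyn(\sM)((N,0))$ by the graphs that have a loop or a vertex of positive genus. The quotient map is a quasi-isomorphism \cite{CGP}. Graphs with a double edge vanish because they have an odd symmetry. For odd $N\geq3$ the wheel $W_N$ is a cycle with nonzero homology class, see \cite[Section 9]{grt} and \cite[Theorem 2.6]{CGP}. We represent $\sigma_N$ by a cocycle $\sigma$ on the quotient, so that $\sigma(W_N)\neq 0$, and we write $\sigma'=\sigma\circ\pi_*$.

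\subsection{A recursion relation in genus zero}
Consider $\MM_{0,S\sqcup a}$, with $a$ a distinguished marking. On a boundary divisor $\iota_D:D\to\MM_{0,S\sqcup a}$, let $\psi$ and $\psi'$ be the classes at the two branches of the node, with $\psi$ on the side of $a$. For $i\geq 1$ set
\[
H_i=\sum_{r+r'=i-1}\psi^r(-\psi')^{r'}.
\]
For odd $i$ the next lemma is the genus zero case of Mumford's formula \cite{Mumford}.

\begin{lemma}\label{lem:recursion}
In $H^{2i}(\MM_{0,S\sqcup a})$ we have
\begin{equation}\label{equ:recursion}
\kappa_i+(-\psi_a)^i=\sum_{s\in S}\psi_s^i-\sum_D\iota_{D*}H_i .
\end{equation}
\end{lemma}
\begin{proof}
Let $E$ be the left-hand side minus the right-hand side. The self-intersection of $D$ contributes $-(\psi+\psi')H_i=-\psi^i+(-\psi')^i$ to $\iota_D^*E$. Hence $\iota_D^*E=E\otimes 1+1\otimes E$, where the node is the distinguished marking of the second factor. This vanishes by induction on $n=|S|$.

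Below the top degree, the homology of $\MM_{0,S\sqcup a}$ comes from the boundary \cite{Keel}. So only the case $i=n-2$ remains. There the classes $\kappa_i$, $\psi_a^i$ and $\psi_s^i$ have integral $1$. A divisor with $m$ markings on the side away from $a$ contributes $(-1)^m$. Thus
\[
\int E=1+(-1)^n-n+\sum_{m=2}^{n-1}(-1)^m\binom nm=0.\qedhere
\]
\end{proof}

\section{Adjoining a BV operator}\label{sec:P}

\subsection{The modular operad $\sP$}
Let $\sP$ be obtained from $\sM$ by adjoining a symmetric element $\Delta$ of type $(0,2)$, of degree $1$ and weight $2$, subject only to
\[
\Delta\circ\Delta=0,\qquad \Delta\circ 1=0 .
\]
Thus $\sP((0,1))=\Q 1$ and $\sP((0,2))=\Q\,\id\oplus\Q\Delta$. For stable $(g,S)$, the space $\sP((g,S))$ is spanned by $\sM$-decorated stable graphs with one $\Delta$ on every edge and on some of the legs. The degree of an element is nonnegative and at most its weight.

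We write $\Delta_sx$ for $x$ with $\Delta$ attached to the leg $s$. In all formulas a newly created $\Delta$ is the first tensor factor. Set $d\Delta=d\,\id=d1=0$, and for $x\in\sM((g,S))$ of stable type set
\begin{equation}\label{equ:d}
dx=\sum_{s\in S}\Delta_s(\psi_s\cap x)-\sum_\gamma\frac1{|\Aut\gamma|}\,\Delta_\gamma(\iota_\gamma^!x).
\end{equation}
Here $\gamma$ runs over the stable graphs with one edge, $\iota_\gamma^!$ is the Gysin pullback along the gluing map, and $\Delta_\gamma$ puts $\Delta$ on the edge. This is the formula for the infinitesimal Givental action. Its relation to the BV operad in genus zero is studied in \cite{KMS,DSV}.

\begin{prop}\label{prop:P}
Formula \eqref{equ:d} makes $\sP$ a dg modular operad. For fixed $g$ and $m$ we have $\dim H_m(\sP((g,n)))=O(n^{2m})$.
\end{prop}
\begin{proof}
We first check that $d$ respects the compositions of $\sM$. Let $x$ be a pushforward along a gluing map with one edge. By the intersection formula for boundary strata \cite[Appendix A]{GP}, the second sum in \eqref{equ:d} consists of transverse terms and of an excess term with the factor $-\psi-\psi'$. In the Leibniz rule, the former are the boundary terms of the factors. The latter gives their $\psi$-terms at the two glued legs.

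Next we forget a leg $t$. The term with $\Delta_t$ vanishes. The divisor $D_{st}$, on which $s$ and $t$ meet, gives a term with $\Delta_s$, and this accounts for the correction in $\pi^*\psi_s=\psi_s-D_{st}$. The other divisors sum to the pullback of the boundary. So $d$ extends to a derivation. In $d^2x$, each term with two copies of $\Delta$ in different places occurs in both orders and cancels, and the other terms contain $\Delta\circ\Delta$.

For the estimate, filter $\sP((g,n))$ by the number of legs carrying $\Delta$. The associated graded is an exterior algebra on $n$ generators, tensored with the dual of the first page of the weight spectral sequence for $H^\bullet(\M_{g,n})$. It thus suffices to show that $b_m(\M_{g,n})=O(n^{2m})$. The fiber of $\M_{g,n}\to\M_{g,3}$ is an iterated fibration of punctured surfaces with $b_1\leq 2g+n$. Its $r$-th Betti number is therefore at most $\binom nr(2g+n)^r$. The homology of $\M_{g,3}$ with coefficients in a local system has dimension at most a constant times the rank. The Leray spectral sequence gives the claim.
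\end{proof}

\subsection{Polynomiality}
Fix $g$ and a finite set $A$, with $A\neq\emptyset$ or $g\geq 2$. A map of finite sets $\phi:S\to T$ induces a chain map
\[
\phi^*:\sP((g,A\sqcup T))\to\sP((g,A\sqcup S)),
\]
which composes each leg $t\in T$ with $c_{|\phi^{-1}(t)|+1}$. This is functorial in $\phi$, and for an inclusion it forgets legs. Functors of this kind are used for holomorphic forms on $\MM_{g,n}$ in \cite{FA}. Let
\[
\sP^{\geq K}\subset\sP((g,A\sqcup S))
\]
be the subcomplex of elements that vanish whenever one forgets legs in $S$ so that fewer than $K$ of them remain. It is zero if $|S|<K$.

\begin{lemma}\label{lem:poly}
If $K\geq 2W+2$, then the inclusion $\sP^{\geq K}\to\sP^{\geq K-1}$ is zero on homology in weights $\leq W$.
\end{lemma}
\begin{proof}
We use the decomposition into cross effects, as in \cite{Pirashvili}. Fix $s_0\in S$. For $t\in S\setminus s_0$ let $e_t$ be induced by the map $S\to S$ that sends $t$ to $s_0$ and fixes the rest. The $e_t$ are commuting idempotents, so that
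\[
\sP((g,A\sqcup S))=\bigoplus_{T\subset S\setminus s_0}C_T,
\]
where $e_t$ acts on $C_T$ by $0$ for $t\in T$ and by $1$ otherwise. Forgetting the legs outside $T\sqcup s_0$ shows that the complex $C_T$ depends only on $r=|T|$. Call it $C_r$. Then
\[
\dim H_m(\sP((g,|A|+1+n)))=\sum_r\binom nr\dim H_m(C_r)
\]
for all $n$. Proposition \ref{prop:P} forces $H_m(C_r)=0$ for $r>2m$. Hence $C_r$ is acyclic in weights $\leq W$ if $r>2W$.

The sum of the $C_T$ with $|T|\geq K-1$ consists of the elements killed by forgetting down to any subset of $S$ that contains $s_0$ and has fewer than $K$ elements. It lies between $\sP^{\geq K}$ and $\sP^{\geq K-1}$, and it is acyclic in weights $\leq W$.
\end{proof}

Let $\delta:\sP((g,A\sqcup[p]))\to\sP((g,A\sqcup[p-1]))$ be the alternating sum of the maps forgetting one element of $[p]$.

\begin{lemma}\label{lem:cech}
The sequence $\cdots\xrightarrow{\delta}\sP((g,A\sqcup[1]))\xrightarrow{\delta}\sP((g,A\sqcup[0]))\xrightarrow{\delta}\sP((g,A))$ is exact.
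\end{lemma}
\begin{proof}
It suffices to give an extra degeneracy. This is a linear map that adds a leg $u$, commutes with forgetting the legs in $[p]$, and is a right inverse to forgetting $u$. It need not commute with $d$. If $A\neq \emptyset$, compose a fixed leg in $A$ with $c_3$.

Suppose that $A=\emptyset$, and consider one of the graphs spanning $\sP((g,[p]))$. Delete its legs, and then repeatedly delete univalent vertices of genus zero together with their edges. For a remaining vertex $y$, let $A_y$ be the set of its remaining half-edges. If $(g_y,A_y)$ is stable, let $\omega_y$ be the pullback of $\psi_u$ from $\MM_{g_y,A_y\sqcup u}$. Replace the decoration $x_y$ by $\omega_y\cap\pi_u^!x_y$, sum over these $y$, and divide by $2g-2$.

Forgetting a leg in $[p]$ changes neither these vertices nor the sets $A_y$. It commutes with our map by base change and the projection formula. Forgetting $u$ gives the identity because $\sum_y(2g_y-2+|A_y|)=2g-2$.
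\end{proof}

\subsection{Comparing Feynman transforms}
In $\Feyn(\sP)$ we allow stable vertices decorated by $\sP$, and bivalent vertices of genus zero decorated by $\Delta$. The differential is $\partial=d+\partial_c$, where $\partial_c$ contracts edges. Setting $\Delta=0$ gives a chain map $q:\Feyn(\sP)\to\Feyn(\sM)$. We analyze it as in \cite[Section 5]{Willwacher}.

\begin{prop}\label{prop:compare}
For $h\geq 2$ the map $q:\Feyn(\sP)((h,0))\to\Feyn(\sM)((h,0))$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
Expand every decoration by $\sP$ into a graph. A generator is then an $\sM$-decorated stable graph with a nonempty word on each edge. The letters are $\Delta$ and a bar $|$, which stands for an edge of the Feynman transform, and they alternate. The kernel of the surjection $q$ is spanned by the generators with at least one $\Delta$.

Filter the kernel by the number of letters $\Delta$, and then by the number of edges of the stable graph. In each weight these filtrations are finite. The remaining differential deletes a bar at either end of a word containing $\Delta$. For $r\geq 1$ let $w=\Delta|\cdots|\Delta$ have $r$ letters $\Delta$. The four words $|w|$, $|w$, $w|$, $w$ span an acyclic complex. Hence the kernel is acyclic.
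\end{proof}

Now consider graphs of genus $g\geq2$ with one leg $a$. Every $Z\in\Feyn(\sP)((g,1))$ has a unique expression $Z=\sum_{r}Z_rv^r$. Here the leg of $Z_r$ is at a stable vertex, and $v^r$ denotes a string of $r$ bivalent vertices attached to it. We fix the sign of $v$ so that
\begin{equation}\label{equ:v}
(\partial Z)_r=\partial Z_r-\Delta_aZ_{r+1}.
\end{equation}
This is the homotopy quotient by the circle action at $a$, as in \cite{Willwacher}. The maps $q_r(Z)=q(Z_r)$ are chain maps, and $q_0=q$.

\begin{lemma}\label{lem:psi}
The map $q_r$ is chain homotopic to $\psi^r\cap q$.
\end{lemma}
\begin{proof}
Let $s_r(Z)$ be the image under $q$ of the coefficient of $\Delta_a$ in $Z_r$. By \eqref{equ:d} and \eqref{equ:v} we have $s_r\partial+\partial s_r=\psi\cap q_r-q_{r+1}$.
\end{proof}

\section{A transgression of the wheel}\label{sec:wheel}
In this section $N=2j-1$ with $j\geq 3$.

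Let $G_p$ be the complex spanned by connected graphs of genus $N$ with a distinguished vertex $o$, whose other vertices are at least trivalent. All vertices have genus zero, and edges have degree $1$. The half-edges at $o$ are called \emph{hairs} and are colored by elements of $[p]$. We extend colors multilinearly to $\Q^{[p]}$.

The differential $\partial$ contracts the edges that are not loops. When the edge of a hair is contracted, the half-edges arriving at $o$ inherit its color. Let $\delta^\vee:G_{p-1}\to G_p$ be the alternating sum of the recolorings by the increasing injections $[p-1]\to[p]$.

\begin{prop}\label{prop:wheel}
There are chains $\Xi_p\in G_p$ for $0\leq p\leq j$, and $\Phi_p\in G_p$ for $1\leq p\leq j$, of degrees $2N+p$ and $2N+p-1$, with the following properties.
\begin{enumerate}
\item All graphs occurring in them have no loops and at least $j$ hairs.
\item We have $\partial\Xi_0=0$, $\Xi_j=0$, and $\partial\Xi_p=\pm(\Phi_p-\delta^\vee\Xi_{p-1})$ for $1\leq p\leq j$.
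\item The chain $\Phi_p$ is a combination of graphs in which every hair is colored by a difference of two colors.
\item Forgetting that $o$ is distinguished, we have $\sigma(\Xi_0)\neq 0$.
\end{enumerate}
\end{prop}

We will construct an invariant polynomial of degree $j$ with values in graphs, and take its transgression forms.

\subsection{Trivalent diagrams}
A \emph{diagram} on a set $S$ is a connected graph with a distinguished vertex $o$, whose hairs are labeled bijectively by $S$ and whose other vertices are trivalent. It is oriented by an ordering of its edges. Let $\cJ(S)$ be the span of the diagrams modulo the IHX relation: the three splittings of a four-valent vertex other than $o$ sum to zero, the new edge being first. We twist the action of the permutations of $S$ by the sign.

We picture a diagram with $o$ deleted, so that the hairs become legs. It may then be disconnected, and a loop at $o$ becomes a \emph{strut}, that is, an edge whose two ends are legs. Because of the twist, a diagram without struts is oriented by an ordering of its internal edges.

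Splitting two hairs $s,t$ off $o$ defines an operation $b_{s,t}$, which joins two legs at a new vertex with a new leg. After the twist it is antisymmetric in $s,t$, and it satisfies the Jacobi identity by IHX. We need two further consequences of IHX.

First, a diagram vanishes if it has a loop whose stem leads to another trivalent vertex, since the other two terms of the relation at the stem have a double edge. Second, for a diagram $D$ on $\{y_1,\dots,y_j,x\}$,
\begin{equation}\label{equ:invariance}
\sum_{l=1}^jb_{y_l,x}D\quad\text{is, up to sign, a diagram with a loop at a trivalent vertex.}
\end{equation}
To see this, for each half-edge $e\neq x$ move $x$ to the vertex of $e$, and then split $x$ and $e$ off that vertex. Call the result $D_e$, and sum over all $e$. The three terms at a trivalent vertex cancel by IHX, leaving the sum in \eqref{equ:invariance}. On the other hand, the two terms from the ends of an edge cancel each other. This leaves only the term in which $e$ is the opposite end of $x$, and that term has a loop.

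\subsection{A weight system}
We use Barannikov's calculus of cyclic words with an odd trace \cite{Barannikov}. To a word $w$ in graded letters, possibly empty, assign a symbol $\langle w\rangle$ of parity $|w|+1$, with $\langle uw\rangle=(-1)^{|u||w|}\langle wu\rangle$. Form the free graded commutative algebra on these symbols. For odd letters $a,b$ that occur exactly once, define an odd operator by
\[
\partial_{ab}\big(\langle aubw\rangle R\big)=\langle u\rangle\langle w\rangle R,\qquad
\partial_{ab}\big(\langle au\rangle\langle bw\rangle R\big)=\langle uw\rangle R .
\]
Both rules are symmetric in $a,b$.

Operators for disjoint pairs of letters anticommute. This is clear if they act on different symbols. Since the rules obey the Koszul sign convention, the other cases may be checked for even words $t,u,w,x$. There $\partial_{ce}\partial_{ab}$ acts by
\begin{gather*}
\langle atcubwex\rangle\mapsto\langle utxw\rangle,\qquad
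\langle atbucwex\rangle\mapsto-\langle t\rangle\langle w\rangle\langle xu\rangle,\qquad
\langle atcu\rangle\langle bwex\rangle\mapsto\langle uw\rangle\langle xt\rangle,\\
\langle atbucw\rangle\langle ex\rangle\mapsto\langle wux\rangle\langle t\rangle,\qquad
\langle at\rangle\langle bucw\rangle\langle ex\rangle\mapsto\langle wtux\rangle,
\end{gather*}
and $\partial_{ab}\partial_{ce}$ gives the negatives.

To evaluate a diagram without struts, regard its half-edges as odd letters. Multiply the even elements $\langle abc\rangle+\langle acb\rangle$ over its trivalent vertices, and apply the operators of the internal edges in the given order. The IHX relation holds. Indeed, one of its terms is $\langle(ab+ba)(ce+ec)\rangle$, and each cyclic word occurs in two of the three terms with opposite signs, as $\langle abce\rangle=-\langle bcea\rangle$.

Let $D$ be a diagram on $\{y_1,\dots,y_j\}$. If $D$ with $o$ deleted is connected and has first Betti number $j$, define $J(D)$ as the coefficient of
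\[
\langle\,\rangle\,\langle y_1\rangle\cdots\langle y_j\rangle
\]
in its evaluation. Otherwise set $J(D)=0$. The symbols $\langle y_l\rangle$ are even, so $J$ is symmetric in the legs. The diagrams on which $J$ is nonzero have genus $N$ when $o$ is included.

\begin{lemma}\label{lem:Jzero}
The functional $J$ vanishes on diagrams that have a loop, a vertex with two legs, or two adjacent vertices that both have a leg.
\end{lemma}
\begin{proof}
Loops were treated above. Two legs at one vertex stay adjacent in a cyclic word throughout the evaluation. In the third case apply IHX to the connecting edge. Two terms have the same value by the symmetry of $J$, and the last has a vertex with two legs.
\end{proof}

\begin{lemma}\label{lem:Jwheel}
Regard $W_N$ as a diagram on $\{s_1,\dots,s_N\}$, with $o$ its center, and let $\widetilde W$ be its antisymmetrization in $\cJ$. Then
\[
J(b_{s_2,s_3}b_{s_4,s_5}\cdots b_{s_{N-1},s_N}\widetilde W)\neq 0.
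\]
\end{lemma}
\begin{proof}
Antisymmetrizing amounts to putting the even letter $s=\sum_l\theta_ls_l$ on every leg, with odd scalars $\theta_l$, and extracting the coefficient of $\theta_1\cdots\theta_N$. A vertex with rim half-edges $a,b$ then contributes $\langle b(sa-as)\rangle$. Contracting the rim gives, up to a sign,
\[
\partial_{ba}\langle b\,\mathrm{ad}_s^N(a)\rangle
=\pm\sum_{r=0}^N(-1)^r\binom Nr\langle s^r\rangle\langle s^{N-r}\rangle
=\pm2\sum_{r\text{ even}}\binom Nr\langle s^r\rangle\langle s^{N-r}\rangle .
\]
The last step uses that $N$ is odd and that the symbols $\langle s^r\rangle$ anticommute.

We now have to replace one letter $s$ by an odd letter $y$, and join the others in $j-1$ pairs, in all possible ways. Joining letters in different symbols lowers the number of symbols by one. By the rules above, joining two letters in the same symbol acts, up to a fixed sign, as
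\begin{equation}\label{equ:chord}
\langle susw\rangle\mapsto\langle uy\rangle\langle w\rangle+(-1)^{|u||w|}\langle wy\rangle\langle u\rangle,
\end{equation}
where $y$ is the new leg. We start with two symbols and must end with $j+1$, so every step is of type \eqref{equ:chord}.

The pairs therefore form non-crossing chords in two discs, and each chord puts a letter $y$ into one of its two adjacent regions. The unpaired letter lies in the second disc. The first disc has more regions than letters $y$, so it contains the empty region. Take as the root of each disc the empty region, or the region with the unpaired letter, respectively. The only contributing term is then the one in which every chord puts its letter on the side away from the root.

To find the sign, we make the single replacement first, and then treat the chords from the leaves to the root. The order does not matter because the joining operations are even. Every step then reads $\langle ssw\rangle\mapsto\langle y\rangle\langle w\rangle$. No sign arises, since $\langle y\rangle$ is even and no word has more than one odd letter. All contributions thus have the same sign, and there is at least one.
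\end{proof}

\subsection{The transgression forms}
Let $\mathfrak l$ be the free graded Lie algebra on odd generators $x_0,\dots,x_p$, with differential $x_l\mapsto-\frac12[x_l,x_l]$. Given Lie monomials $f_1,\dots,f_j$, let $S$ be the set of occurrences of letters in them. The monomials define a composite $f:\cJ(S)\to\cJ(\{y_1,\dots,y_j\})$ of operations $b$, and they color $S$ by $[p]$. Set
\[
\Theta(f_1,\dots,f_j)=\sum_D\frac{J(fD)}{|\Aut D|}\,D\ \in G_p,
\]
where the finite sum is over isomorphism classes of diagrams on $S$. The signs from permuting the odd generators undo the twist in $\cJ(S)$.

This defines a graded symmetric multilinear form on $\mathfrak l$. It is invariant under the adjoint action by \eqref{equ:invariance} and Lemma \ref{lem:Jzero}. It is also a chain map, up to a fixed sign. Indeed, the contractions of edges away from $o$ sum to zero because $J$ respects IHX. The contraction of the edge of a hair is the transpose of $b$, and so corresponds to the differential of the generator on that hair.

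\begin{proof}[Proof of Proposition \ref{prop:wheel}]
We follow the simplicial Chern--Weil construction \cite{BSS}. For $a_0,\dots,a_m\in\{0,x_0,\dots,x_p\}$ consider the connection $\lambda=\sum_lt_la_l$ over the $m$-simplex with barycentric coordinates $t_l$. Its curvature is
\begin{equation}\label{equ:curvature}
R=\sum_{l=1}^m\mathrm dt_l\,(a_l-a_0)-\frac14\sum_{l,l'}t_lt_{l'}\,[a_l-a_{l'},a_l-a_{l'}].
\end{equation}
By the Bianchi identity and invariance, $\Theta(R,\dots,R)$ is closed. Let $I(a_0,\dots,a_m)$ be its integral over the simplex. This is zero for $m=0$ and for $m>j$, and Stokes' formula gives
\[
\partial I(a_0,\dots,a_m)=\pm\sum_l(-1)^lI(a_0,\dots,\widehat{a_l},\dots,a_m).
\]
We set $\Phi_p=I(x_0,\dots,x_p)$ and $\Xi_p=I(0,x_0,\dots,x_p)$. Then (2) holds, and (3) follows from \eqref{equ:curvature}.

The integral $I(a_0,\dots,a_m)$ involves $m$ single letters and $j-m$ brackets of two letters. Its graphs thus have $2j-m\geq j$ hairs and $2N+m-1$ edges. A loop of $D$ at a trivalent vertex persists in $fD$. If $D$ has a strut, then $fD$ is disconnected, or has a vertex with two legs, or has two adjacent vertices with legs. In each case $J(fD)=0$, which proves (1).

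Finally, $\Xi_0$ is a nonzero multiple of $\Theta(x_0,[x_0,x_0],\dots,[x_0,x_0])$. By Lemma \ref{lem:Jwheel} it contains $W_N$ with a nonzero coefficient. With $o$ deleted, each of its graphs has $N$ vertices and $N$ internal edges. No vertex has two hairs, as this would give a double edge. Hence no component is a tree, and every component is a circle with hairs.

The remaining graphs in $\Xi_0$ are therefore unions of at least two wheels with a common center. Such a union is the boundary of the graph in which one wheel is pulled off along a bridge, because every other edge of that graph lies in a triangle. This proves (4).
\end{proof}

Let $\xi\in\gr_0\Feyn(\sP)((N,1))$ be obtained from $\Xi_0$ by attaching a leg at $o$. It is a cycle by (1) and (2), and $\sigma'(\xi)\neq0$ by (4).

\section{Attaching a wheel to a cycle}\label{sec:attach}
Let $(h,n)=(0,1)$, or let $n=0$ and $h\geq 2$. For a finite set $S$ let $F(S)$ be the complex spanned by graphs of genus $h$ with $n$ legs and one marked vertex, which carries additional legs $S$. The unmarked vertices are as in $\Feyn(\sP)$. The marked vertex, of genus $g$ and with other half-edges $A$, is decorated by any element of $\sP((g,A\sqcup S))$, with one exception:
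\begin{equation}\label{equ:exception}
\text{if $g=0$ and $|A|=1$, then the marked vertex must have positive weight.}
\end{equation}
The differential $\partial=d+\partial_c$ and the maps $\phi^*$ preserve this condition. Note that $F([0])=\Feyn(\sP)((h,n+1))$. We call $z\in F([0])$ \emph{reduced} if $\delta z=0$ in $F(\emptyset)$.

We write $z|\xi$ for the result of joining the leg $0$ of $z$ to the leg of $\xi$ by an edge. We call a bridge \emph{critical} if one of its sides has genus $N$, weight zero and no legs.

\begin{prop}\label{prop:attach}
Let $z\in\Feyn(\sP)((h,n+1))$ be a reduced cycle of weight $W>0$. Let $N>h$ be odd with $N\geq 10W+3$. Then there is a cycle
\[
Z=z|\xi+B\ \in\Feyn(\sP)((h+N,n))
\]
of weight $W$ such that no graph in $B$ has a critical bridge. If $(h,n)=(0,1)$, then all weight in a graph of $B$ is carried by the string at the leg and by the stable vertex at which this string ends.
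\end{prop}

\begin{proof}
Write $N=2j-1$, so that $j\geq5W+2$.

\emph{Step 1: an auxiliary complex.}
Let $D\in G_p$ be a graph with at least three hairs, with hair set $S$ and coloring $\phi:S\to[p]$. Let $\Gamma\in F([p])$ be a graph of weight $W$. Define $D*\Gamma$ by identifying $o$ with the marked vertex of $\phi^*\Gamma\in F(S)$, and decorating the other vertices of $D$ by points. We call the edges of $D$ \emph{new}.

We claim that $D*\Gamma$ has no critical bridge. First consider a new bridge. The side with the marked vertex has positive weight. If the other side has genus $N$, then the part of $D$ on the side of $o$ is a tree. Since the vertices other than $o$ are at least trivalent, this tree is $o$ alone and $|S|=1$, a contradiction.

Next consider a bridge in $\Gamma$. The side away from the marked vertex has genus at most $h<N$. So if the bridge is critical, the part of $\Gamma$ on the marked side has genus zero, weight zero and no legs. For the same reason it is the marked vertex alone, with $|A|=1$. This contradicts \eqref{equ:exception}, and the claim follows.

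The \emph{shape} of a decorated graph records the graph, the marked vertex, the new edges, and the genus and weight of each vertex. Let $\cG$ be the complex spanned by all $\sP$-decorated graphs whose shape arises from that of some $D*\Gamma$ by contracting edges. Forgetting the marking and the set of new edges gives a chain map $\cG\to\Feyn(\sP)((h+N,n))$.

Contractions do not create critical bridges. If $(h,n)=(0,1)$, then $\Gamma$ is a string of bivalent vertices ending at the marked vertex. Hence every chain in the image of $\cG$ has the properties required of $B$. Since $\partial(z|\xi)=\pm\Xi_0*z$, it suffices to show that $\Xi_0*z$ is a boundary in $\cG$.

\emph{Step 2: transgression.}
By Lemma \ref{lem:cech}, applied at the marked vertex, the sequence of the $F([p])$ is exact for $\delta$. As $z$ is a reduced cycle, we can successively choose $z_p\in F([p])$ of weight $W$ with
\[
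\delta z_1=z,\qquad \delta z_{p+1}=\partial z_p\quad(p\geq1).
\]
For $D$ without loops we have $\partial(D*\Gamma)=\partial D*\Gamma\pm D*\partial\Gamma$. We also have $\delta^\vee D*\Gamma=D*\delta\Gamma$. Proposition \ref{prop:wheel} therefore gives, for $1\leq p\leq j$,
\[
\partial(\Xi_p*z_p)=\pm\Phi_p*z_p\pm\Xi_{p-1}*\delta z_p\pm\Xi_p*\delta z_{p+1}.
\]
With suitable signs the sum of these equations telescopes, and $\Xi_j=0$. So $\Xi_0*z$ is homologous in $\cG$ to a cycle
\[
\Psi=\sum_{p=1}^j\pm\Phi_p*z_p .
\]

\emph{Step 3: the cycle $\Psi$ is a boundary.}
For a graph in $\cG$ let $S$ be the set of new half-edges at the marked vertex. Let $\cG^{\geq K}\subset\cG$ be the subspace in which this vertex is decorated by $\sP^{\geq K}$. By Proposition \ref{prop:wheel}(3), forgetting any one element of $S$ kills the marked decorations in $\Psi$. Since $|S|\geq j$, we get $\Psi\in\cG^{\geq j}$.

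The differential $d$ preserves $\cG^{\geq K}$. Contracting an edge uses at most two elements of $S$, and it commutes with forgetting the others. Hence $\partial_c\cG^{\geq K}\subset\cG^{\geq K-2}$. By Lemma \ref{lem:poly} and the K\"unneth formula for each shape, the inclusion $\cG^{\geq K}\to\cG^{\geq K-1}$ is zero on $d$-homology if $K\geq2W+2$.

Call the sum of the degrees of the decorations the \emph{inner degree}. It lies between $0$ and $W$. It is lowered by one by $d$ and preserved by $\partial_c$. We show by induction on $m\leq W+1$ that $\Psi$ is homologous to a cycle $\Psi_m\in\cG^{\geq j-3m}$ whose components have inner degree $\geq m$.

Take $\Psi_0=\Psi$. For $m\leq W$ the component of $\Psi_m$ of inner degree $m$ is $d$-closed. As $j-3m\geq2W+2$, it equals $dC$ for some $C\in\cG^{\geq j-3m-1}$ of inner degree $m+1$. Then $\Psi_{m+1}=\Psi_m-\partial C$ is as required. Finally, $\Psi_{W+1}=0$ for degree reasons.
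\end{proof}

\section{The proof of Theorem \ref{thm:main1}}\label{sec:proof1}
Let $N=g$, and let $z\in\Feyn(\sP)((0,2))$ be the string of $i$ bivalent vertices. It is a cycle of weight $2i$, and it is reduced because $\Delta\circ1=0$. Since $N\geq 20i+3$, Proposition \ref{prop:attach} yields, after a change of sign if necessary, a cycle
\[
Z=\xi v^i+B\ \in\Feyn(\sP)((N,1)).
\]
A graph of weight $2i$ with the string $v^i$ on its leg has a critical bridge. Hence $q_i(Z)=\xi$, and Lemma \ref{lem:psi} gives
\begin{equation}\label{equ:psi pairing}
\sigma'(\psi^i\cap qZ)=\sigma'(\xi)\neq0 .
\end{equation}
The recursion relation converts this into a statement on $\kappa_i$.

\begin{lemma}\label{lem:kappa}
We have $\sigma'\big((\kappa_i+(-\psi)^i)\cap qZ\big)=0$.
\end{lemma}
\begin{proof}
Let $a$ be the leg. Define a functional $\eta$ on the weight $2i$ part of $\sP((0,S\sqcup a))$, for $|S|\geq2$, as follows. For $x,x'\in\sM$, with $a$ a leg of $x$, set
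\[
\eta(\Delta_sx)=\int_x\psi_s^{i-1}\quad(s\in S),\qquad
\eta(x\circ\Delta\circ x')=\int_{x\times x'}H_i .
\]
Set $\eta=0$ on $\Delta_ax$ and on all elements that do not contain exactly one $\Delta$. By \eqref{equ:d} and Lemma \ref{lem:recursion},
\begin{equation}\label{equ:eta}
\eta(dx)=\int_x\big(\kappa_i+(-\psi_a)^i\big).
\end{equation}
Moreover, $\eta$ is unchanged when a leg $s\in S$ is composed with $c_m$, $m\geq3$. If $s$ does not carry $\Delta$, this holds because $\psi$-classes restrict to $\psi$-classes. If it does, it holds because $H_i=\psi^{i-1}$ for $\psi'=0$.

Consider the graphs in which the leg is at a stable vertex that carries all the weight $2i$. Let $\hat\eta$ replace the decoration of that vertex by its value under $\eta$ times the class of a point, and by zero if the vertex has positive genus. By the last observation, $\hat\eta$ commutes with $\partial_c$ up to sign, modulo graphs with a vertex of positive genus. Hence $\sigma'\hat\eta\,\partial_c=0$.

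By Proposition \ref{prop:attach}, the chains $Z_0$ and $\Delta_aZ_1$ consist of such graphs. Equation \eqref{equ:v} says that
\[
dZ_0+\partial_cZ_0-\Delta_aZ_1=0 .
\]
The functional $\sigma'\hat\eta$ kills the last two terms. By \eqref{equ:eta}, its value on the first term is the expression in the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By \eqref{equ:psi pairing}, the class $\psi^i\pi^*\sigma_g$ is nonzero in $\gr_{2i}H_c^{2g+2i}(\M_{g,1})$. Now let $i$ be even. Using $\pi^*\kappa_i=\kappa_i-\psi^i$ and Lemma \ref{lem:kappa}, we find
\[
\sigma(\kappa_i\cap\pi_*qZ)=\sigma'\big((\kappa_i-\psi^i)\cap qZ\big)=-2\sigma'(\psi^i\cap qZ)\neq0 .
\]
Thus $\kappa_i\sigma_g$ pairs nontrivially with the cycle $\pi_*qZ$, and it is nonzero in $\gr_{2i}H_c^{2g+2i}(\M_g)$.
\end{proof}

\section{The proof of Theorem \ref{thm:main2}}\label{sec:proof2}
We need a supply of reduced cycles in genus $h\geq2$. They come from the universal curve.

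\begin{lemma}\label{lem:Pi}
There is a chain map $\Pi:\Feyn(\sP)((h,0))\to\Feyn(\sP)((h,1))$ of degree $2$ and weight $2$, with reduced image, such that $q\Pi=\pi^!q$.
\end{lemma}
\begin{proof}
Call the new leg $a$. For $r\geq0$ and $x\in\sM$ of stable type, set $D_rx=\psi_a^r\cap\pi_a^!x$. The universal curve over a boundary stratum is the union of the universal curves of its factors, so $D_r$ is a derivation for the gluing operations. We extend it to the decorations in $\Feyn(\sP)$ by $D_r\Delta=0$.

For a leg $s$ of $x$, let $X_sx$ be the composite of $x$ at $s$ with
\[
X=\Delta_{t'}c_3-\Delta_tc_3\in\sP((0,\{t,t',a\})),
\]
where $t$ is glued to $s$. We claim that
\begin{equation}\label{equ:D}
dD_rx-D_rdx=\Delta_aD_{r+1}x+
\begin{cases}\sum_sX_sx&\text{if $r=0$,}\\0&\text{if $r>0$.}\end{cases}
\end{equation}
For $x\in\sM$, the first term on the right is the $\psi_a$-term of \eqref{equ:d}. The two summands of $X_s$ come from $\psi_s=\pi_a^*\psi_s+D_{sa}$ and from the boundary divisor $D_{sa}$. They disappear for $r>0$ because $\psi_aD_{sa}=0$. For $x=\Delta$ both sides vanish, since $\Delta$ is odd. Both sides are derivations, as $X$ is antisymmetric in $t,t'$. This proves \eqref{equ:D}.

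Let $\Pi'$ apply $\sum_rD_r(-)v^r$ to one vertex, in all possible ways. By \eqref{equ:v} and \eqref{equ:D}, the commutator $[\partial,\Pi']$ is the sum of the $X_s$ over all half-edges $s$. Let $\Pi''$ subdivide one edge by a vertex decorated by $X$, in all possible ways. This needs no direction on the edge, because reversing it changes the sign of $X$ and exchanges two odd edges. Contracting the two halves shows that $[\partial,\Pi'']$ is also the sum of the $X_s$, for the appropriate sign of $\Pi''$.

Thus $\Pi=\Pi'-\Pi''$ is a chain map, and clearly $q\Pi=\pi^!q$. Forgetting $a$ kills the terms with $r>0$ since $\Delta\circ1=0$. It kills those with $r=0$ since $\pi_{a*}\pi_a^!=0$, and it sends $X$ to $\Delta-\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By section \ref{sec:GK}, the associated graded of $\mu_N$ is dual, up to sign, to the chain map
\[
L=\big(\pi_*(\psi\cap-)\otimes\sigma'\big)\circ\rho .
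\]
We show that $L$ is surjective onto the homology in weight $w$. Let $y\in\gr_w\Feyn(\sM)((h,0))$ be a cycle. By Proposition \ref{prop:compare} it lifts to a cycle $\tilde y\in\Feyn(\sP)((h,0))$. Then $z=\Pi\tilde y$ is a reduced cycle of weight $W=w+2$, and $N\geq 10W+3$. Let $Z=z|\xi+B$ be as in Proposition \ref{prop:attach}.

The cocycle $\sigma'$ has weight zero, so only critical bridges contribute to $L$. There are none in $qB$. In a graph of $q(z|\xi)$ the joining edge is the only one, by the argument of Step 1 in the proof of Proposition \ref{prop:attach}. Hence \eqref{equ:kappa0} gives
\[
L(qZ)=\pm\sigma'(\xi)\,\pi_*(\psi\cap\pi^!y)=\pm(2h-2)\sigma'(\xi)\,y .
\]
This proves the first assertion. The second follows because the weights of $H_c^\bullet(\M_h)$ are at most $6h-6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The proof of Theorem \ref{thm:main1} for $i=2$ gives $\gr_4H_c^{2g+4}(\M_g)\neq0$ for odd $g\geq43$. For even $g\geq106$ apply Theorem \ref{thm:main2} with $h=43$, $w=4$ and $N=g-43$. This gives $H_c^{2g+7}(\M_g)\neq0$.

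By Theorem \ref{thm:main2}, a single nonzero group $H_c^{2h+k}(\M_h)$ disproves $(V_{k+3m})$ for all $m\geq1$. Such groups exist for $k=0$ and $k=4$, and for $k=2$ we have $H_c^6(\M_2)\neq0$. So $(V_k)$ fails for all $k\geq3$. The cases $k=0$ and $k=2$ are due to \cite{CGP} and \cite{PW2}.
\end{proof}

\end{document}
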